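\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amsfonts,amsthm,algorithm,algorithmic,url}
\newcommand{\reals}{{\mbox{\bf R}}}
\newcommand{\integers}{{\mbox{\bf Z}}}
\newcommand{\ones}{{\mathbf 1}}
\newcommand{\rank}{\mathop{\rm rk}}
\newcommand{\Select}{\textsc{Select}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\title{Fixed Points of Non-Expansive Maps in Every Polyhedral Norm
in Quasi-Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the acceleration of non-smooth fixed-point iterations that are
non-expansive in a non-Euclidean norm. For every norm whose unit ball is a
polytope with $m$ facets, we give a deterministic method that reaches relative
residual $\epsilon$ in $m^{O(\log m)}\log(1/\epsilon)$ evaluations of the map.
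Its total running time is polynomial in this number and in the size of the
data. The convergence is therefore linear, with no contraction factor, error
bound or differentiability assumed. At the price of a second logarithmic
factor, the method needs only the directions of the facets, and not the norm
itself. To our knowledge, this is the first running time for general polyhedral
norms that is polylogarithmic in $1/\epsilon$ and not exponential in the size of
the norm's description. The proof reduces the problem to a search game in which
each answer rules out a single index, and then solves that game.
\end{abstract}

\section{Introduction}

The subject of this paper is the problem
\begin{equation}\label{fp}
\text{find $x\in\reals^n$ with $x=f(x)$,}
\end{equation}
where $f:\reals^n\to\reals^n$ is known only through evaluations and need not be
smooth. We assume that (\ref{fp}) has a solution $x^\star$, and that $f$ is
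non-expansive in a polyhedral norm:
\[
\|f(x)-f(x')\|_A\le \|x-x'\|_A,\qquad \|u\|_A=\|Au\|_\infty .
\]
Here $A\in\reals^{p\times n}$ has rank $n$, so the unit ball has at most $m=2p$
facets. Every norm whose unit ball is a polytope has this form. Given
$R\ge\|x^\star\|_A$ and $\epsilon\in(0,R]$, the task is to find $x$ with
$\|x-f(x)\|_A\le\epsilon$.

The classical iterations solve this problem slowly. In any norm, the averaged
iteration needs $O((R/\epsilon)^2)$ steps \cite{CSV14} and Halpern's iteration
needs $O(R/\epsilon)$ steps \cite{SS17}. For a $\gamma$-contraction, the step
count of the plain iteration is proportional to $1/(1-\gamma)$. Methods that use
their history, such as Anderson acceleration \cite{And65}, are often much faster
in practice. Zhang, O'Donoghue and Boyd \cite{ZOB20} made Anderson acceleration
globally convergent for maps that are non-expansive in $\ell_2$ or contractive in
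any norm. Two of the questions they left open are whether a speed-up can be proved
for non-smooth maps, and how to treat maps that are merely non-expansive in a
non-Euclidean norm.

A strong answer to both would be a method whose cost is a power of
$\log(R/\epsilon)$, does not involve $\gamma$, and is not exponential in the
dimension. We give such a method for all polyhedral norms with a moderate number
of facets.
\begin{itemize}
\item The method uses $m^{O(\log m)}\log(2R/\epsilon)$ evaluations of $f$, and its
other work is polynomial in this number and in the size of the data
(Theorem~\ref{main}). The number of evaluations does not depend on the entries
of $A$.
\item If only the facet directions are known, then $m^{O(\log m)}$ times a squared
logarithm of evaluations suffices, with the same kind of time bound
(Theorem~\ref{weights}).
\item The method also applies to contractions of convex subsets, and to
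contractions of polyhedral cones in the Thompson and Hilbert metrics
(Corollary~\ref{metric}).
\end{itemize}

The result has limits. The bound is quasi-polynomial in $m$, not polynomial.
It gives nothing useful for norms with exponentially many facets, such as
$\ell_1$, so the question for arbitrary norms remains open. The method is a new
one, and we prove nothing about the algorithm of \cite{ZOB20}. Its constants are
large, and we do not propose it for practical use.

\paragraph{Related work.}
In the Euclidean norm, the ellipsoid method solves (\ref{fp}) in time polynomial
in $n$ and $\log(R/\epsilon)$ \cite{STW93}. Polynomially many evaluations suffice
for $\ell_\infty$ \cite{CLY25} and for all $\ell_p$ norms \cite{HLSW25}, but these
algorithms are not known to find their query points efficiently. Daskalakis,
Farina and Zhang \cite{DFZ26} obtained polynomial time for even $p$, and for other
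norms with a polynomial potential of low degree. For the $\ell_\infty$ norm on a
cube, a subexponential algorithm \cite{FH26} and a quasi-polynomial one
\cite{SF26} were followed by a polynomial one. The last is contained in OpenAI's
work on linear programming \cite{Ope26}, and we rely on Fearnley's account of it
\cite{Fea26}. For $A=I$ that result is stronger than ours.

The $\ell_\infty$ algorithms do not transfer to $\|\cdot\|_A$ by a change of
variables. They evaluate the map throughout a cube in $\reals^p$, while our map is
defined only on the range of $A$, and there is usually no non-expansive retraction
onto that subspace. For example, the points $(2,-1,-1)$, $(-1,2,-1)$ and
$(-1,-1,2)$ of the plane $u_1+u_2+u_3=0$ are all within distance $3/2$ of
$(1/2,1/2,1/2)$, but no point of the plane is within $3/2$ of all three. A
non-expansive extension of the map exists \cite{McS34}, but the formula for it
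requires a global optimization involving $f$.

We borrow several devices from \cite{Ope26,Fea26}: multiplicative weights on
guesses of a constant number of coordinates, thresholds measured from a pivot
coordinate, query points that minimize a weighted sum of hinge functions, and a
recursion of logarithmic depth in which a failed call rewards correct guesses.
In the problem solved in \cite{Fea26}, each answer gives a direction in every
coordinate, and results are combined by coordinatewise medians. An evaluation of
our $f$ yields information about only one coordinate. The new ingredients are the
reduction in \S\ref{reduction} and a recursion that works with this weaker
feedback. The recursion uses a price for each coordinate, a separate market for
each candidate answer, and coordinatewise minima. The way we carry weights between
phases resembles the mixing of past posteriors in online learning \cite{BW02}.
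The only algorithmic results we use without proof are linear programming and
convex minimization in polynomial time \cite{GLS88}.

\paragraph{Outline.}
The search game and the reduction to it are in \S\ref{exclusion}. We build a
strategy for the game in \S\ref{strategy} and analyze it in \S\ref{analysis}.
Examples follow in \S\ref{examples}, extensions in \S\ref{extensions}, and open
questions in \S\ref{conclusions}. The appendix bounds the arithmetic cost.

\subsection{Notation and definitions}

We write $[m]=\{1,\dots,m\}$, $\ones$ for the vector of ones, and $e_j$ for the
$j$th unit vector. Inequalities, minima and floors of vectors are taken
coordinatewise. The vectors $a_1,\dots,a_m$ are the rows of $A$ followed by the
rows of $-A$, so that $\|u\|_A=\max_i a_i^Tu$.

Let $\gamma\in(0,1)$. As in \cite{ZOB20}, we call $f$
\emph{quasi-$\gamma$-contractive} about $x^\star$ if
\[
\|f(x)-x^\star\|_A\le\gamma\|x-x^\star\|_A\quad\text{for all $x$.}
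\]
Such a map need not be continuous.

Running times are counted in bit operations, with rational input data and
rational values of $f$. The \emph{size of the data} is the bit length of the input
plus the largest bit length of a value returned by $f$. All constants in
$O(\cdot)$ are absolute.

\section{Acceleration by exclusion}\label{exclusion}

We first isolate the combinatorial problem, and then show that any strategy for it
gives a fixed-point method.

\subsection{The exclusion game}

Fix integers $m\ge2$ and $N\ge1$. In each round, the player asks a vector
$y\in\integers^m$ and receives an index $i\in[m]$. This answer is \emph{valid} for
a vector $h\in\{0,\dots,N\}^m$ if
\begin{equation}\label{valid}
y_i-h_i<\max_{u\in[m]}\,(y_u-h_u).
\end{equation}
A valid answer thus excludes one index from the set where $y-h$ is largest. The
player \emph{wins} if there is no $h$ for which all answers are valid. No answer
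to $y=h$ is valid for $h$, so exhaustive search wins. We want to win with few
rounds and little computation.

\subsection{From fixed points to exclusions}\label{reduction}

Algorithm~\ref{alg:outer} treats a question $y$ as a guess of the numbers
$a_i^Tx^\star$, in units of $\eta$ and up to a common shift. Usually no point of
$\reals^n$ matches the guess, so the algorithm evaluates $f$ at a best fit. The
point $f(x)$ cannot fit better than $x$, and the index at which it fits worst is
the answer.

\begin{algorithm}[h]
\caption{\textbf{Acceleration by exclusion}}\label{alg:outer}
\begin{algorithmic}[1]
\STATE {\bfseries Input:} matrix $A$, map $f$, factor $\gamma\in(0,1)$, radius $R$,
tolerance $\epsilon$.
\STATE Set $\eta=(1-\gamma)\epsilon/4$ and $N=2\lceil R/\eta\rceil$.
\FOR{each question $y$ of a strategy for the game with parameters $m,N$}
\STATE Find $x\in\reals^n$ that minimizes $\max_j\,(a_j^Tx-\eta y_j)$, and
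evaluate $f(x)$.
\STATE {\bf If} $\|x-f(x)\|_A\le\epsilon$, return $x$.
\STATE Answer with an index $i$ that maximizes $a_i^Tf(x)-\eta y_i$.
\ENDFOR
\STATE Report failure.
\end{algorithmic}
\end{algorithm}

Line 4 is a linear program, and it has a solution because its objective is
coercive. For later use, we allow it to be solved with an additive error of up to
$\eta$ in the objective.

\begin{lemma}\label{lem:reduction}
Suppose that $\zeta\in\reals^p$ satisfies $\|\zeta\|_\infty\le R$, and that
\[
\|Af(x)-\zeta\|_\infty\le\gamma\|Ax-\zeta\|_\infty
\]
at every point $x$ where Algorithm~\ref{alg:outer} evaluates $f$. Then there is an
$h\in\{0,\dots,N\}^m$ for which all answers in line 6 are valid. In particular,
with a winning strategy the algorithm returns in line 5.
\end{lemma}

\begin{proof}
Extend $\zeta$ to $(\zeta,-\zeta)\in\reals^m$, and put
\[
V(x)=\max_j\,(a_j^Tx-\zeta_j),\qquad
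h_j=\lfloor\zeta_j/\eta\rfloor+\lceil R/\eta\rceil\in\{0,\dots,N\}.
\]
The hypothesis says that $V(f(x))\le\gamma V(x)$. Consider a round that reaches
line 6. Then $\epsilon<\|x-f(x)\|_A\le V(x)+V(f(x))\le2V(x)$, so
$(1-\gamma)V(x)>2\eta$.

Let $s=\max_j(a_j^Tx-\eta y_j)$, and let $u$ attain the maximum in $V(x)$. Then
\[
\eta y_u-\zeta_u\ \ge\ a_u^Tx-s-\zeta_u\ =\ V(x)-s.
\]
The point $f(x)$ is a competitor in line 4, so the answer $i$ satisfies
$a_i^Tf(x)-\eta y_i\ge s-\eta$. Therefore
\[
\eta y_i-\zeta_i\ \le\ a_i^Tf(x)-\zeta_i-s+\eta\ \le\ \gamma V(x)-s+\eta.
\]
Subtracting the two bounds and dividing by $\eta$ gives
$y_u-\zeta_u/\eta>y_i-\zeta_i/\eta+1$. Taking floors of $\zeta_u/\eta$ and
$\zeta_i/\eta$ changes the difference of the two sides by less than $1$. Hence
$y_u-h_u>y_i-h_i$.
\end{proof}

The vector $\zeta$ is not required to lie in the range of $A$. We use this
freedom in \S\ref{extensions}.

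\section{A strategy for the exclusion game}\label{strategy}

Suppose that all answers are valid for some $h$. Define the \emph{excess} of $u$ at
$x\in\integers^m$, and the \emph{rank} of $i$ at $x$, by
\[
\xi_u(x)=x_u-h_u,\qquad \rank(x,i)=\#\{u\mid \xi_u(x)>\xi_i(x)\}.
\]
These quantities are unknown to the player. A valid answer has rank at least $1$,
and no index has rank $m$.

We build a hierarchy of procedures. The one at level $d$ tries to return an index
of rank at least $r_d$, where
\[
r_0=1,\qquad r_d=\lfloor 10r_{d-1}/9\rfloor+1 .
\]
Let $D$ be the first level with $r_D\ge m$, so $1\le D\le\lceil\log_{10/9}m\rceil$.
Level $D$ cannot meet its target. We will show that each such failure
substantially increases the weight of a correct guess about $h$, which can happen
only a limited number of times.

Let $\tau$ be the least positive integer with
\begin{equation}\label{tau}
2^{\tau/6}\ge16m^3(3m^2\tau)^D,
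\end{equation}
and set $B=3m^2\tau$ and $K=B^D$. Since $D=O(\log m)$, we have $\tau=O(\log^2m)$
and $K=m^{O(\log m)}$.

\subsection{Markets}

A \emph{bet} is an element $b=(u,v,\alpha,\beta)$ of
\[
\mathcal B=[m]^2\times\{-N,\dots,N\}^2 .
\]
A \emph{market} has a fixed \emph{cap} $c\in\integers^m$ and a fixed
\emph{candidate} $i\in[m]$. Its state consists of positive weights $w(b)$ on the
bets and positive prices $\lambda_1,\dots,\lambda_m$. In this market, the bet $b$
is the guess that $h_u-h_i=\alpha$ and $h_v-h_i=\beta$. It assigns to a point $x$
the penalty
\[
U_b(x)=\max\{0,\ x_u-c_i-\alpha,\ x_v-c_i-\beta\}.
\]
If the guess is right, we call the bet \emph{true}. There is one true bet for each
ordered pair $(u,v)$, and its penalty is
\begin{equation}\label{true}
U_b(x)=\max\{0,\ \xi_u(x)-\xi_i(c),\ \xi_v(x)-\xi_i(c)\}.
\end{equation}
The \emph{position} of the market is any minimizer of
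\begin{equation}\label{psi}
\Psi(x)=\sum_{b\in\mathcal B}w(b)U_b(x)-\sum_{j=1}^m\lambda_jx_j
\qquad\text{over $x\in\integers^m$, $x\le c$.}
\end{equation}
The prices push the position up towards the cap, and the bets push it down.

\begin{lemma}\label{lem:balance}
The minimum in (\ref{psi}) is attained. Every minimizer $x$ satisfies
$x\ge(\min_jc_j-N)\ones$ and
\begin{align}
\sum_{b:\ U_b(x)>0}w(b)&\le\sum_{j=1}^m\lambda_j,\label{bal1}\\
\sum_{b:\ U_b(x+e_j)>U_b(x)}w(b)&\ge\lambda_j\qquad\text{whenever $x_j<c_j$.}
\label{bal2}
\end{align}
\end{lemma}

\begin{proof}
If $x_j<\min_kc_k-N$, then $x+e_j\le c$, and all terms of the penalties that
involve coordinate $j$ are nonpositive at $x+e_j$. Passing to $x+e_j$ therefore
leaves the penalties unchanged and lowers $\Psi$. So the minimization may be
restricted to a finite box, and the lower bound on $x$ holds.

Passing from $x$ to $x-\ones$ lowers each positive penalty by $1$ and leaves the
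others at $0$. Thus $\Psi(x-\ones)\ge\Psi(x)$ is (\ref{bal1}). Passing to $x+e_j$
raises each penalty by $0$ or $1$. Thus $\Psi(x+e_j)\ge\Psi(x)$ is (\ref{bal2}).
\end{proof}

A market at position $x$ can be updated in two ways.
\begin{itemize}
\item A \emph{confirmation} multiplies $w(b)$ by $3/2$ for every bet with
$U_b(x)>0$, and halves all prices.
\item A \emph{raise of $j$}, allowed when $x_j<c_j$, halves $w(b)$ for every bet
with $U_b(x+e_j)>U_b(x)$, and multiplies $\lambda_j$ by $3/2$.
\end{itemize}
The position is recomputed after each update.

\begin{lemma}\label{lem:count}
Suppose that a market starts with total weight at most $1$ and all prices equal to
$1/m$. Then its total weight never exceeds $2$. As long as it has had at most
$\tau$ confirmations, each $j$ has been raised fewer than $2\tau$ times.
\end{lemma}

\begin{proof}
By (\ref{bal1}) and (\ref{bal2}), neither update increases
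$\sum_bw(b)+\sum_j\lambda_j$, so this sum is always at most $2$. After $n_j$ raises
of $j$ and at most $\tau$ confirmations, we have
$2\ge\lambda_j\ge(3/2)^{n_j}2^{-\tau}/m$. By (\ref{tau}), $\log_2(2m)\le\tau/6$, and
hence $n_j\log_2(3/2)\le7\tau/6$. Finally $\log_2(3/2)>7/12$, so $n_j<2\tau$.
\end{proof}

\subsection{Selecting an index of high rank}

The procedure $\Select$ in Algorithm~\ref{alg:select} runs one market for each
candidate. It passes the coordinatewise minimum of their positions to the level
below. If the index that comes back is at its cap, this counts as a confirmation
of that candidate. Otherwise the index is raised in a market that was holding it
down. The initial weights come from \emph{priors} $\pi_1,\dots,\pi_m$, which are
positive functions on $\mathcal B$, each of total mass at most $1$.

\begin{algorithm}[h]
\caption{$\Select(d,c)$}\label{alg:select}
\begin{algorithmic}[1]
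\STATE {\bf If} $d=0$, ask the question $c$ and return the answer.
\STATE For each $i\in[m]$, open market $i$ with cap $c$, candidate $i$, weights
$\pi_i$ and prices $1/m$.
\LOOP
\STATE Let $x^i$ be the position of market $i$, and let $x=\min_i x^i$.
\STATE $j=\Select(d-1,x)$.
\IF{$x_j=c_j$}
\STATE Apply a confirmation to market $j$.
\STATE {\bf If} it was the $\tau$th one in that market, save the \emph{record}
$(j,w)$, where $w$ is that market's weight function, and return $j$.
\ELSE
\STATE Choose $i$ with $x^i_j=x_j$, and apply a raise of $j$ to market $i$.
\ENDIF
\ENDLOOP
\end{algorithmic}
\end{algorithm}

By Lemma~\ref{lem:count}, each market is updated at most $\tau+2m\tau$ times before
the call returns. A call therefore makes at most $B$ direct recursive calls,
whatever the answers are. It follows that $\Select(D,c)$ asks at most $K$ questions
and saves at most $1+B+\dots+B^{D-1}\le K$ records.

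\subsection{Carrying weights between phases}

A single run of $\Select$ is too short to identify even one coordinate of $h$ when
$N$ is large. We therefore repeat it, and mix the saved records into the priors.
The complete strategy is Algorithm~\ref{alg:game}.

\begin{algorithm}[h]
\caption{\textbf{Strategy for the exclusion game}}\label{alg:game}
\begin{algorithmic}[1]
\STATE Set $\kappa=1/(2m^3)$ and $P=m^3\lceil\log_2|\mathcal B|\rceil+1$. Set
$\pi_i(b)=1/|\mathcal B|$ for all $i$ and $b$.
\FOR{phase $1,\dots,P$}
\STATE Discard old records, and run $\Select(D,0)$ with the current priors.
\STATE For each $i$, replace $\pi_i$ by
$\displaystyle(1-\kappa)\pi_i+\frac{\kappa}{2K}\sum_{\text{records }(i,w)}w$.
\ENDFOR
\end{algorithmic}
\end{algorithm}

A phase saves at most $K$ records, each of total weight at most $2$. So the priors
stay positive, with mass at most $1$. By Lemma~\ref{lem:balance}, all questions lie
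in $\{-DN,\dots,0\}^m$.

\section{Analysis of the convergence rate}\label{analysis}

The proof has three steps. We first show that a failing call rewards a true bet.
We then deduce that Algorithm~\ref{alg:game} wins, and finally we return to
(\ref{fp}).

In the first two steps we suppose, for a contradiction, that all answers in a run
of Algorithm~\ref{alg:game} are valid for some $h\in\{0,\dots,N\}^m$. We say that a
call $\Select(d,c)$ is \emph{sound} if the index $i$ it returns satisfies
$\rank(c,i)\ge r_d$.

\paragraph{Step 1: Every phase rewards a true bet.}
Calls at level $0$ are sound by (\ref{valid}), and the call at level $D$ is not.
In a given phase, choose an unsound call $\Select(d,c)$ with $d$ as small as
possible. Then $d\ge1$, and all of its recursive calls are sound. Let $(i,w)$ be
its record. We claim that
\begin{equation}\label{gain}
w(b)\ge2^{\tau/6}\pi_i(b)\quad\text{for some true bet $b$ of market $i$.}
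\end{equation}

Put
\[
\theta=\xi_i(c),\qquad S=\{u\mid\xi_u(c)>\theta\},\qquad s=|S|,\qquad r=r_{d-1}.
\]
Since the call is unsound, $s\le r_d-1\le10r/9$, and so
\begin{equation}\label{band}
s-r\le s/10 .
\end{equation}
We follow the $s^2$ true bets $b_{uv}$ of market $i$ with $(u,v)\in S\times S$.

Consider any iteration that updates market $i$, and let $j$ be the index returned
in line 5. We have $x\le x^i\le c$. We also have $x_j=x^i_j$, for either type of
update. Because the recursive call is sound, there is a set $Q$ of $r$ indices
with
\begin{equation}\label{above}
\xi_u(x^i)\ \ge\ \xi_u(x)\ >\ \xi_j(x)\ =\ \xi_j(x^i)\qquad\text{for all $u\in Q$.}
\end{equation}
If $\xi_j(x^i)\ge\theta$, then (\ref{above}) and $x^i\le c$ imply $Q\subseteq S$.

Suppose that the update is a confirmation. Then $j=i$ and $x^i_i=c_i$, so
$\xi_j(x^i)=\theta$ and $Q\subseteq S$. In particular $s\ge r\ge1$, since
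confirmations do occur. By (\ref{true}) and (\ref{above}), $b_{uv}$ has a positive
penalty whenever $u\in Q$ or $v\in Q$. By (\ref{band}), the number of our bets
multiplied by $3/2$ is at least
\[
s^2-(s-r)^2\ge0.99\,s^2 .
\]

Suppose that the update is a raise of $j$. All terms in (\ref{true}) are integers,
so $b_{uv}$ is halved only if $j\in\{u,v\}$ and the term $\xi_j(x^i)-\theta$
attains the maximum in (\ref{true}). In that case $j\in S$ and
$\xi_j(x^i)\ge\theta$, so $Q\subseteq S$. Moreover, by (\ref{above}), neither $u$
nor $v$ lies in $Q$. Hence a raise of $j\in S$ halves at most $2(s-r)\le s/5$ of
our bets, and a raise of $j\notin S$ halves none.

Market $i$ has exactly $\tau$ confirmations. By Lemma~\ref{lem:count}, it has fewer
than $2\tau s$ raises of indices in $S$. Using $\log_2(3/2)>7/12$, we get
\[
\sum_{u,v\in S}\log_2\frac{w(b_{uv})}{\pi_i(b_{uv})}
\ \ge\ \tau\cdot0.99\,s^2\cdot\frac7{12}-2\tau s\cdot\frac s5
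\ \ge\ \frac{\tau s^2}{6}.
\]
The largest of the $s^2$ terms is at least $\tau/6$, which proves (\ref{gain}).

\paragraph{Step 2: The strategy wins.}
Consider the product of the prior weights of all $m^3$ true bets,
\[
\Pi=\prod_{i,u,v\in[m]}\pi_i(u,v,\,h_u-h_i,\,h_v-h_i).
\]
At the end of a phase, each factor is multiplied by at least $1-\kappa$. By
(\ref{gain}) and (\ref{tau}), one factor is multiplied by at least
\[
\frac{\kappa}{2K}\,2^{\tau/6}\ \ge\ \frac{16m^3K}{4m^3K}\ =\ 4 .
\]
Since $(1-\kappa)^{m^3}\ge1/2$, each phase at least doubles $\Pi$. Initially
$\Pi=|\mathcal B|^{-m^3}$, so after $P$ phases $\Pi>1$. This is impossible, because
every factor is at most $1$. Hence no such $h$ exists.

The strategy asks at most $PK$ questions. The appendix shows that its running time
is polynomial in $PK$. We have proved the following.

\begin{theorem}\label{game}
For any answers, Algorithm~\ref{alg:game} wins the exclusion game after at most
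\[
T=PK=m^{O(\log m)}\log(2N)
\]
questions. It can be implemented with $T^{O(1)}$ bit operations.
\end{theorem}

\paragraph{Step 3: Rate of convergence.}
From now on, Algorithm~\ref{alg:outer} uses the strategy of
Algorithm~\ref{alg:game}. If $f$ is quasi-$\gamma$-contractive about $x^\star$, then
Lemma~\ref{lem:reduction} applies with $\zeta=Ax^\star$. For non-expansive maps we
use the standard device of shrinking towards the origin (see, for example,
\cite{CLY25,DFZ26}).

\begin{lemma}\label{lem:shrink}
Let $f$ be non-expansive in a norm $\|\cdot\|$, with a fixed point $x^\star$ such
that $\|x^\star\|\le R$. Let $\delta\in(0,1)$ and $\tilde f=(1-\delta)f$. Then the
fixed point $z$ of the contraction $\tilde f$ satisfies $\|z\|\le2R$, and
\[
\|x-\tilde f(x)\|\le\delta R\quad\Longrightarrow\quad\|x-f(x)\|\le4\delta R .
\]
\end{lemma}

\begin{proof}
The identity $z-x^\star=(1-\delta)(f(z)-f(x^\star))-\delta x^\star$ gives
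$\|z-x^\star\|\le R$. If $\|x-\tilde f(x)\|\le\delta R$, then $\|x-z\|\le R$, since
$\tilde f$ is a $(1-\delta)$-contraction. Hence
$\|f(x)\|\le\|x-x^\star\|+\|x^\star\|\le3R$. The claim follows from
$x-f(x)=x-\tilde f(x)-\delta f(x)$.
\end{proof}

For non-expansive $f$, we take $\delta=\epsilon/(4R)$ and run
Algorithm~\ref{alg:outer} on $\tilde f$, with factor $1-\delta$, radius $2R$ and
tolerance $\delta R$. In both cases, each question costs one evaluation of $f$ and
one linear program. Combining Lemmas~\ref{lem:reduction} and~\ref{lem:shrink} with
Theorem~\ref{game} gives our main result.

\begin{theorem}\label{main}
Let $x^\star$ be a fixed point of $f$, let $\|x^\star\|_A\le R$, and let
$0<\epsilon\le R$. A point $x$ with $\|x-f(x)\|_A\le\epsilon$ can be found
deterministically with
\begin{enumerate}
\item[(a)] $m^{O(\log m)}\log(2R/\epsilon)$ evaluations, if $f$ is non-expansive in
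$\|\cdot\|_A$;
\item[(b)] $m^{O(\log m)}\log\big(2R/((1-\gamma)\epsilon)\big)$ evaluations, if $f$
is quasi-$\gamma$-contractive about $x^\star$ for a known $\gamma$.
\end{enumerate}
In both cases, the running time is polynomial in this bound and in the size of
the data.
\end{theorem}

Part (a) is a global linear rate. Run the method with tolerances
$R2^{-1},R2^{-2},R2^{-4},\dots$ in turn. Then there is a $C=m^{O(\log m)}$ such
that, for all $k\ge C$, the smallest residual seen in the first $k$ evaluations is
at most $R\,2^{-k/C}$.

\section{Examples}\label{examples}

We list some classes of problems to which the results apply.

\paragraph{Piecewise affine maps.}
Let $f$ be continuous and piecewise affine. Suppose that each of its linear parts
$J$ satisfies $AJ=HA$ for some matrix $H$, depending on $J$, whose absolute row
sums are at most $1$. Splitting a segment into its affine pieces shows that $f$ is
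non-expansive in $\|\cdot\|_A$. This is the usual form of a polyhedral Lyapunov
certificate \cite{MP89}. Theorem~\ref{main} needs neither the pieces nor the
matrices $H$, and its evaluation count does not depend on the number of pieces.

\paragraph{Sums of max-norms.}
Split $u$ into blocks $u^1,\dots,u^k\in\reals^q$, and let
$\|u\|=\sum_l\|u^l\|_\infty$. This norm is natural for coupled max-type iterations
in which the sensitivities of all blocks to any one block add up to at most $1$. It
has $(2q)^k$ facets, so the factor $m^{O(\log m)}$ is $\exp(O(k^2\log^2(2q)))$.

\paragraph{Lipschitz norms.}
On a connected graph with edge lengths $\sigma_{ij}$, consider the functions $u$
that vanish at a fixed vertex, with the norm
$\max_{ij}|u_i-u_j|/\sigma_{ij}$ taken over the edges. It has at most two facets
per edge. By Theorem~\ref{weights} below, the edge lengths need not be known.

\paragraph{Max-plus inequalities.}
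Consider any system, possibly infinite, of inequalities
$x_i\le\max_j(c_j+x_j)$, each with its own index $i$ and its own coefficients
$c_j\in\reals\cup\{-\infty\}$. Suppose that it has a solution
$x^\star\in\{-N,\dots,0\}^m$. Suppose also that an oracle, given $x$, either accepts
$x$ or reports the index $i$ of one violated inequality. In the second case
$x^\star_i-x_i<x^\star_j-x_j$ for some $j$, so $i$ is a valid answer to $y=-x$ for
$h=-x^\star$. Theorem~\ref{game} therefore finds a solution in time
$m^{O(\log m)}(\log 2N)^{O(1)}$, using only this separation oracle.

\section{Extensions to more general settings}\label{extensions}

\paragraph{Certificates of expansion.}
Algorithm~\ref{alg:outer} is informative even when its hypothesis is false. The
idea of using a Lipschitz extension for this purpose appears, for $\ell_\infty$, in
\cite{CLY25}.

\begin{proposition}\label{certificate}
Let $f:\reals^n\to\reals^n$ be arbitrary, and run Algorithm~\ref{alg:outer} with
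$R\ge\|f(0)\|_A/(1-\gamma)$. Let $X$ consist of $0$ and the points where $f$ was
evaluated. If the algorithm reports failure, then some $x,x'\in X$ satisfy
$\|f(x)-f(x')\|_A>\gamma\|x-x'\|_A$.
\end{proposition}

\begin{proof}
Suppose that there is no such pair. Define $F:\reals^p\to\reals^p$ by McShane's
formula,
\[
F_k(\chi)=\min_{x\in X}\big((Af(x))_k+\gamma\|\chi-Ax\|_\infty\big).
\]
Then $F$ is a $\gamma$-contraction in $\ell_\infty$, and $F(Ax)=Af(x)$ for $x\in X$.
Its fixed point $\zeta$ satisfies
$\|\zeta\|_\infty\le\|F(0)\|_\infty/(1-\gamma)\le R$. So Lemma~\ref{lem:reduction}
applies, and the algorithm does not fail.
\end{proof}

\paragraph{Norms known only through their facet directions.}
For $\sigma\in\reals^p$ with positive entries, let
\[
\|u\|_\sigma=\max_k|(Au)_k|/\sigma_k .
\]
A row with a large enough weight $\sigma_k$ does not affect the norm, so $A$ may
list more directions than are needed. We now find a fixed point without knowing
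$\sigma$. The search for $\sigma$ turns out to be a second exclusion game.

\begin{theorem}\label{weights}
Let $\omega\ge2$, and let $f$ be non-expansive in $\|\cdot\|_\sigma$ for an unknown
$\sigma\in[1,\omega]^p$. Suppose that $f$ has a fixed point with
$\|x^\star\|_A\le R$, and let $0<\epsilon\le R$. Given $A,\omega,R$ and $\epsilon$, a
point with $\|x-f(x)\|_A\le\epsilon$ can be found deterministically with
$m^{O(\log m)}\log^2(\omega R/\epsilon)$ evaluations. The running time is polynomial
in this bound and in the size of the data.
\end{theorem}

\begin{proof}
We may assume $p\ge2$, by repeating a row. Note that
$\|u\|_\sigma\le\|u\|_A\le\omega\|u\|_\sigma$. Put
\[
\delta=\frac{\epsilon}{4\omega R},\qquad \tilde f=(1-\delta)f,\qquad
\nu=\frac\delta6,\qquad N'=\Big\lceil\frac{\lceil\log_2\omega\rceil}{\nu}\Big\rceil .
\]
We play the exclusion game with parameters $p,N'$, and arrange that all answers are
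valid for the vector $h$ with $h_k=\lfloor(\ln\sigma_k)/\nu\rfloor\in\{0,\dots,N'\}$.

Given a question $y\le0$, compute a rational vector $\hat\sigma$ with
$|\ln\hat\sigma_k-\nu y_k|\le\nu$ for all $k$. Run Algorithm~\ref{alg:outer} on
$\tilde f$ in the norm $\|\cdot\|_{\hat\sigma}$, with factor $1-\delta/2$, tolerance
$\delta R/2$, and radius $\max\{R,\,2\|\tilde f(0)\|_{\hat\sigma}/\delta\}$.

Suppose that this run returns a point $x$. Since $\hat\sigma_k\le e^\nu\le2$, we have
$\|x-\tilde f(x)\|_\sigma\le\|x-\tilde f(x)\|_A\le\delta R$. Lemma~\ref{lem:shrink},
applied in $\|\cdot\|_\sigma$, gives $\|x-f(x)\|_A\le4\delta\omega R=\epsilon$, and we
stop.

Otherwise, checking all pairs as in Proposition~\ref{certificate}, we find
$x\ne x'$ and an index $i$ with
\[
|(Ag)_i|/\hat\sigma_i>(1-\delta/2)\|x-x'\|_{\hat\sigma},\qquad
g=\tilde f(x)-\tilde f(x').
\]
Let $u$ maximize $\hat\sigma_k/\sigma_k$ over $k$. Since $\tilde f$ is a
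$(1-\delta)$-contraction in $\|\cdot\|_\sigma$,
\[
|(Ag)_i|/\sigma_i\le(1-\delta)\|x-x'\|_\sigma
\le(1-\delta)\frac{\hat\sigma_u}{\sigma_u}\|x-x'\|_{\hat\sigma}.
\]
Comparing the two inequalities gives
\[
\ln\frac{\hat\sigma_u}{\sigma_u}-\ln\frac{\hat\sigma_i}{\sigma_i}
>\ln\frac{1-\delta/2}{1-\delta}\ge\frac\delta2=3\nu .
\]
Hence $y_u-(\ln\sigma_u)/\nu>y_i-(\ln\sigma_i)/\nu+1$, and therefore
$y_u-h_u>y_i-h_i$. We answer $i$, which is valid for $h$.

By Theorem~\ref{game}, we must stop within $m^{O(\log m)}\log(\omega R/\epsilon)$
questions. Every question satisfies $|y_k|=O(N'\log m)$, so
$|\ln\hat\sigma_k|=O(\log m\log\omega)$. Also $\|\tilde f(0)\|_A\le2\omega R$. Each
inner run therefore uses $m^{O(\log m)}\log(\omega R/\epsilon)$ evaluations, and its
data have polynomial size.
\end{proof}

\paragraph{Other metric spaces.}
The proof of Lemma~\ref{lem:reduction} never uses the linearity of the functions
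$a_i^Tx$. Let $(\mathcal X,\rho)$ be a metric space with
\[
\rho(x,x')=\max_{i\in[m]}\big(\phi_i(x)-\phi_i(x')\big)
\]
for $m\ge2$ known functions $\phi_i$. A \emph{fitting problem} is the minimization
of $\max_i(\phi_i(x)-c_i)$ over $\mathcal X$, for a given $c\in\reals^m$.

\begin{corollary}\label{metric}
Suppose that $f:\mathcal X\to\mathcal X$ satisfies
$\rho(f(x),x^\star)\le\gamma\rho(x,x^\star)$ for all $x$, and that a point $x^0$ with
$\rho(x^0,x^\star)\le R$ is given. Let $0<\epsilon\le R$. Then a point with
$\rho(x,f(x))\le\epsilon$ can be found in
$m^{O(\log m)}\log\big(2R/((1-\gamma)\epsilon)\big)$ rounds. Each round evaluates $f$
once and solves one fitting problem to additive accuracy $(1-\gamma)\epsilon/4$.
The questions are generated in time polynomial in this bound.
\end{corollary}

\begin{proof}
Subtract constants so that $\phi_i(x^0)=0$. Then $\zeta_i=\phi_i(x^\star)$ satisfies
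$|\zeta_i|\le R$. Replace $a_i^Tx$ by $\phi_i(x)$ in Algorithm~\ref{alg:outer}, and
measure the residual by $\rho$. The proof of Lemma~\ref{lem:reduction} applies with
$V(x)=\rho(x,x^\star)$, and Theorem~\ref{game} gives the bound.
\end{proof}

If $\mathcal X$ is a closed convex subset of $\reals^n$ with the metric of
$\|\cdot\|_A$, then fitting is a convex problem. If $\mathcal X$ is the interior of a
pointed cone $\{x\mid b_k^Tx\ge0,\ k=1,\dots,p\}$, the functions $\pm\ln(b_k^Tx)$ give
the Thompson metric. The functions $\ln(b_k^Tx/b_l^Tx)$ give the Hilbert metric on
the rays of the cone. For both metrics the sublevel sets of the fitting objective
are given by linear inequalities, so fitting reduces to bisection over linear
programs. This covers, for example, order-preserving maps of the interior that are
homogeneous of degree $\gamma<1$, which are $\gamma$-contractions in the Thompson
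metric \cite{LN12}.

\section{Conclusions}\label{conclusions}

We have shown that every fixed-point iteration that is non-expansive in a
polyhedral norm can be accelerated to a global linear rate. The cost is
quasi-polynomial in the number of facets, and no regularity of the map is needed.
A similar bound holds when only the facet directions are known.

Two questions remain. The first is whether the exclusion game can be won in
polynomial time. Each of our $O(\log m)$ levels makes $m^{O(1)}$ recursive calls,
whereas the richer feedback in \cite{Ope26,Fea26} allows a constant number. A
polynomial strategy would make Theorem~\ref{main} and Corollary~\ref{metric}
polynomial. The second question concerns arbitrary norms. Every contraction is also
a contraction in some polyhedral norm, but that norm may need exponentially many
facets, and our method then gives no improvement.

\appendix
\section*{Appendix}

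\paragraph{Proof of the running time in Theorem~\ref{game}.}
The set $\mathcal B$ has $m^2(2N+1)^2$ elements, which is too many to list. We show
that the weights have a short description and that positions can be computed from
it. Below, ``polynomial'' means polynomial in $T=PK$. Note that $T$ is at least
$m$, $B$ and $\log_2N$. The whole run performs at most $P(B+\dots+B^D)\le2T$ market
updates.

\emph{Storing the weights.} Fix $(u,v)$. Whether an update changes the weight of
$(u,v,\alpha,\beta)$ is decided by comparing each of $\alpha$, $\beta$ and
$\alpha-\beta$ with one integer threshold. Keep all thresholds used so far for this
pair. They split the range of each of the three quantities into $O(T)$ intervals.
Call the set of integer pairs $(\alpha,\beta)$ given by one interval for each
quantity a \emph{cell}. There are $O(T^3)$ cells. By induction, all priors, market
weights and records are constant on each cell, so we store one value per cell.

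A market is updated at most $B$ times, and each update introduces at most one
factor $2$ in the denominators. Each replacement of the priors introduces a further
factor $4m^3K$. Hence all weights and prices are integer multiples of $1/M$, where
\[
M=|\mathcal B|\,(4m^3K\,2^B)^{P+1}.
\]
They are also at most $2$, so they have polynomial bit length.

\emph{Evaluating $\Psi$ at integer points.} Given $x\in\integers^m$, refine the cells
by the three thresholds at which the maximum in $U_b(x)$ switches. On each refined
cell, $w(b)U_b(x)$ is affine in $(\alpha,\beta)$. The values of $\alpha$ that occur in
a cell form an interval. This interval splits into at most three parts, on each of
which the lower and upper limits for $\beta$ are affine in $\alpha$ with slope $0$ or
$1$. Summing over $\beta$ gives a polynomial in $\alpha$ of degree at most $2$, whose
sum over an interval has a closed form. So $\Psi(x)$ can be computed exactly in
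polynomial time.

\emph{Minimizing $\Psi$.} Formula (\ref{psi}) defines a convex function on
$\reals^m$. It is $2$-Lipschitz in the $\ell_\infty$ norm, since weights and prices
sum to at most $2$. For $t\in[0,1)$, put $x^{(t)}=\lfloor x+t\ones\rfloor$. The floor
commutes with maxima and with integer shifts, so
$U_b(x^{(t)})=\lfloor U_b(x)+t\rfloor$. Since $\int_0^1\lfloor z+t\rfloor\,dt=z$ for
every real $z$,
\begin{equation}\label{round}
\Psi(x)=\int_0^1\Psi(x^{(t)})\,dt .
\end{equation}
The point $x^{(t)}$ takes at most $m+1$ values, found by sorting the fractional parts
of $x$. Thus (\ref{round}) evaluates $\Psi$ at any rational point in polynomial time.

Consider the real box $(\min_jc_j-N)\ones\le x\le c$. It is full-dimensional, and by
Lemma~\ref{lem:balance} it contains all integer minimizers. If $x$ lies in the box,
then so does every $x^{(t)}$. By (\ref{round}), the real minimum over the box
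therefore equals the integer minimum.

A convex function given by an evaluation oracle can be minimized over a
full-dimensional box, up to an error $\mu$ in both value and feasibility, in time
polynomial in the dimension, the bit length of the box and $\log(1/\mu)$
\cite[\S4.3]{GLS88}. Apply this with $\mu$ a small constant multiple of $1/M$, and
clip the result to the box. This gives a point $x$ whose value is within $1/(2M)$ of
the minimum. By (\ref{round}), the best of its roundings $x^{(t)}$ is also within
$1/(2M)$ of the minimum. The values of $\Psi$ at integer points are multiples of
$1/M$, so that rounding is an exact minimizer.

Each of the $O(mT)$ positions needed in the run is thus computed in polynomial time,
which completes the proof. \qed

\end{document}
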